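\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\gm}{\mathfrak{g}}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\nn}[1]{{|\!|\!|#1|\!|\!|}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{The Glassey conjecture in four and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $4$-dimensional Glassey conjecture for general small data, on Minkowski space and on asymptotically flat manifolds. For $C^1$ solutions, we show that the conjecture is false in every dimension $n\ge5$. For solutions with $\pa u\in L^{p-1}_{\rm loc}L^\infty_x$, we prove global existence on Minkowski space above an explicit power $p_*(n)$, which is the golden ratio for $n=5$ and grows like $n/2$, and we give examples showing that it cannot be lowered. For $\Box u=|u_t|^3$ and $n\ge9$, arbitrarily small smooth data with compact support blow up. The existence proofs use $p+1/2$ derivatives of the nonlinearity. The counterexamples come from the singular waves created at the zeros of $u_t$.
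\end{abstract}

\maketitle

\section{Introduction}

In this article we study small data global existence for
\begin{equation}\label{eq}
\Box u=F(\pa u),\qquad (u,u_t)|_{t=0}=(f,g),\qquad x\in\R^n,
\end{equation}
and for its counterpart on asymptotically flat manifolds. The model nonlinearity is $c_1|u_t|^p+c_2|\nabla u|^p$ with $p>1$. Our concern is with data having no symmetry, in dimensions $n\ge4$.

Glassey \cite{Gl} conjectured that small smooth data with compact support give global solutions exactly when
$$p>p_c=1+\frac2{n-1}.$$
For $F=|u_t|^p$ and $p\le p_c$, Zhou \cite{Zh} proved blow up in all dimensions. Existence for $p>p_c$ and $n=2,3$ is due to Hidano and Tsutaya \cite{HT} and Tzvetkov \cite{Tz}. Wang \cite{Wa} extended the three-dimensional theorem to asymptotically flat manifolds. For $n\ge4$, Hidano, Wang and Yokoyama \cite{HWY} treated radial data with $p_c<p<1+2/(n-2)$; see also \cite{HJLW}. Without symmetry, the theorems of Wang \cite[Theorem 1.2]{Wa} and Shao \cite{Sh} need more than $n/2$ classical derivatives of $F$. For $|u_t|^p$ and $n=4$, this means $p>3$ or $p=2$. The recent papers \cite{DW,DLW} describe the nonradial problem as open.

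We prove the conjecture for $n=4$ and show that other critical powers take over for $n\ge5$. The first ingredient is that $v\mapsto|v|^p$ acts on $H^\sigma\cap L^\infty$ for all $\sigma<p+1/2$. This gain goes back to Bourdaud and Meyer \cite{BM} and Oswald \cite{Os} for $p=1$, and to Kateb \cite{Ka} for $p>1$. Pineau and Taylor \cite{PT} used it to find optimal Sobolev thresholds for Schr\"odinger and heat equations, together with nonexistence results for smooth data; see also \cite{CDW}. We combine it with the local energy estimates of \cite{Wa} and with a weighted Strichartz estimate with angular regularity, in the spirit of \cite{St,FW}. The second ingredient is the construction of smooth data for which $u_t$ vanishes on a piece of a null hypersurface. Blow up by concentration along a ray was found by Lindblad \cite{Li} for rough data, and Tao \cite{Ta} used focusing in high dimensions to obtain blow up for systems with smooth nonlinearities.

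We work on the manifolds of \cite{Wa}. The metric $\gm$ is the Minkowski metric plus $g_1+g_2$, where $g_1$ is spherically symmetric and
$$|\pa^a g_i|\les_a\delta\langle x\rangle^{-|a|-\rho_i},\qquad \rho_1>0,\quad\rho_2>1.$$
We assume one of the following:
\begin{itemize}
\item[(H1)] $\delta$ is sufficiently small;
\item[(H2)] the $g_i$ have the form $g_{i,jk}(x)dx^jdx^k$, and $\gm$ is nontrapping.
\end{itemize}

Throughout, $r=|x|$, $v_+=\max(v,0)$ and
$$m=\frac{n-1}2 .$$
Let $\Omega_{ij}=x_i\pa_j-x_j\pa_i$, $Y=(\nabla,\Omega)$ and $\Delta_\omega=\sum_{i<j}\Omega_{ij}^2$. The space $H^\sigma_Y$ has the norm
$$\|f\|_\sigma=\|\Lambda^\sigma f\|_{L^2},\qquad\Lambda=(1-\Delta-\Delta_\omega)^{1/2}.$$
Let $\mathcal F_p$ be the class of functions
$$F(\xi)=\int_{\mathbb S^n}(\omega\cdot\xi)_+^p\,d\nu(\omega),\qquad\xi\in\R^{1+n},$$
where $\nu$ is a finite signed measure. It contains all linear combinations of $|\pa_\alpha u|^p$, $|\nabla u|^p$, $|\pa u|^p$ and $(u_t)_+^p$.

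Our first result contains \cite[Theorem 1.1]{Wa}, which is the case $n=3$, $\sigma=2$. For $n=4$ it covers every $p>p_c=5/3$.

\begin{thm}\label{T1}
Let $n\ge3$, $p>\max(p_c,m)$ and $n/2<\sigma<p+1/2$. Assume {\rm(H1)} or {\rm(H2)}, and consider
$$\Box_\gm u=\sum_{l=1}^Lb_l(u)F_l(\pa u),\qquad b_l\in C^\infty(\R),\quad F_l\in\mathcal F_p .$$
If $f\in L^2$ and $\|(\nabla f,g)\|_\sigma=\ep$ is small enough, there is a unique global solution with $\pa u\in C([0,\infty);H^\sigma_Y)$. It is $C^1$, and $|\pa u|\les\ep\jr^{-m}$.
\end{thm}

The other results concern Minkowski space. A \emph{weak solution} of \eqref{eq} is a distributional solution for which $\pa u$ and $F(\pa u)$ are locally integrable up to $t=0$. It is \emph{strong} on $[0,T]$ if
$$\pa u\in C([0,T];L^2)\cap L^{p-1}([0,T];L^\infty).$$
It is \emph{causal} if it agrees with every Lipschitz solution of the same Cauchy problem defined on a backward light cone. By the energy inequality, strong solutions and locally Lipschitz solutions are unique in backward cones, so they are causal. Set
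$$p_*(4)=\frac53,\qquad p_*(5)=\frac{1+\sqrt5}2,\qquad p_*(6)=2,\qquad p_*(7)=\frac52,$$
$$p_*(n)=\frac{n+1+\sqrt{(n+1)(n-7)}}4\qquad(n\ge8).$$
For $n\ge8$, $p_*(n)$ is the larger root of $(p-1)(m-p)=1$. It is at least $(n-2)/2$, and the smaller root is at most $3/2$.

\begin{thm}\label{T2}
Let $n\ge4$, $p>p_*(n)$ and $F\in\mathcal F_p$. There is $\sigma<p+1/2$ such that \eqref{eq} has a unique global strong solution whenever $f\in L^2$ and $\|(\nabla f,g)\|_\sigma$ is small enough.
\end{thm}

By \emph{small smooth data} we mean a family $(f_\ep,g_\ep)$, $0<\ep\ll1$, which is supported in a fixed ball and is $O(\ep)$ in every $C^k$.

\begin{thm}\label{T3}
Let $F=|u_t|^p$, where $p>1$ is not an even integer, and let $n\ge5$. In each of the following cases, there are small smooth data for which \eqref{eq} has no solution of the stated kind on $[0,2]$:
\begin{enumerate}
\item[(i)] locally Lipschitz solutions, if $p<m$;
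\item[(ii)] strong solutions, if $n\ge6$ and $p<p_*(n)$;
\item[(iii)] causal weak solutions, if $p$ is an odd integer and $p<p_*(n)$.
\end{enumerate}
If $p$ is odd and $(p-1)(m-1-p)>1$, the data in {\rm(iii)} can be taken to be $\ep(f,g)$ with $f,g$ fixed.
\end{thm}

For example, (iii) applies to $p=3$ when $n\ge9$, and with a fixed profile when $n\ge11$. Since $p_c<m$ for $n\ge5$, the conjecture for $C^1$ solutions holds in dimension $n\ge2$ if and only if $n\le4$. Even integers must be excluded, by \cite[Theorem 1.2]{Wa}. For a one-sided power, the obstruction for weak solutions is present for all exponents below the threshold.

\begin{thm}\label{T4}
Let $F=(u_t)_+^p$, $p>1$ and $n\ge5$. Suppose that $p(p-1)<1$ or $(p-1)(m-p)>1$. This covers all $p<p_*(n)$ when $n=5$ or $n\ge8$. Then there are $f,g\in C_0^\infty$ such that, for every small $\ep>0$, \eqref{eq} has no global causal weak solution with data $\ep(f,g)$.
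\end{thm}

Thus $p_*(n)$ cannot be lowered in Theorem \ref{T2}, in any dimension $n\ge4$.

\begin{rem}
Here is the heuristic behind the exponents. If $u_t$ vanishes on a piece of a null hypersurface $\{s=0\}$, the nonlinearity emits a wave with profile $|s|^p$. Consider its part of wavelength $\delta$. On a spherical front it reaches the size $\delta^{p-m}$ for a time $\delta$, which leads to $(p-1)(m-p)=1$. On a conical front it reaches the size $\delta^{p-(n-2)/2}$ at a moving point, for a whole interval of time. On a plane front it keeps the size $\delta^p$ for a time $1/\delta$, which leads to $p(p-1)=1$.
\end{rem}

\begin{rem}
Some questions remain. We do not treat the endpoint $p=p_*(n)$ for $n\ge5$. For $n=5$ and $3/2<p<p_*(5)$, we rule out global strong solutions for $(u_t)_+^p$, but for $|u_t|^p$ we only rule out locally Lipschitz ones. In Theorem \ref{T3}(ii) with $p\notin\mathbb N$, we do not decide whether a weaker solution exists.
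\end{rem}

Sections \ref{S2} and \ref{S3} contain the nonlinear and linear estimates. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S4} and \ref{S5}. The last three sections contain the counterexamples.

\section{Sobolev-type estimates}\label{S2}

Let $\sum_{j\ge0}\chi_j=1$ be a radial dyadic partition of unity, with $\jr\approx2^j$ on the support of $\chi_j$.

\begin{lem}\label{L-Y}
The spaces $H^\sigma_Y$, $\sigma\ge0$, form a complex interpolation scale on which the Riesz transforms are bounded. For integers $k$ we have $\|f\|_k\approx\sum_{|a|\le k}\|Y^af\|_{L^2}$. Moreover,
\begin{align}
\|\jr^\gamma f\|_\sigma^2&\approx\sum_j2^{2j\gamma}\|\chi_jf\|_\sigma^2&&(\gamma\in\R),\label{loc}\\
\|f\|_\sigma^2&\approx\sum_{X\in Y}\|(1-X^2)^{\sigma/2}f\|_{L^2}^2&&(\sigma\ge1),\label{fub}\\
\|\jr^mf\|_{L^\infty}&\les\|f\|_\sigma&&(\sigma>n/2).\label{sob}
\end{align}
\end{lem}

\begin{proof}
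The first assertions follow from the spectral theorem for the commuting operators $\Delta,\Delta_\omega$ and the commutation relations of $Y$. For integer $\sigma$, \eqref{loc} is the Leibniz rule, and the general case follows by interpolation. Similarly, $f\mapsto(1-\chi_0)r^mf$ maps $H^\sigma_Y$ to $H^\sigma(\R\times\mathbb S^{n-1})$. So \eqref{sob} follows from Sobolev embedding on the cylinder and on $\R^n$.

In \eqref{fub}, the translations are handled by Plancherel's theorem. Each $\Omega_{ij}$ preserves the eigenspace $\{-\Delta_\omega=\kappa\}$. On this space $0\le-\Omega_{ij}^2\le\kappa$ and $\sum\|\Omega_{ij}f\|_{L^2}^2=\kappa\|f\|_{L^2}^2$. Jensen's inequality then gives $\sum\||\Omega_{ij}|^\sigma f\|_{L^2}^2\approx\kappa^\sigma\|f\|_{L^2}^2$.
\end{proof}

The next estimate is of the type proved in \cite{BM,Os,Ka,PT}. We include a proof of the version we need.

\begin{lem}\label{L-comp}
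Let $p>1$ and $1/2<\sigma<p+1/2$. For real functions $v$ on the line or the circle,
$$\|v_+^p\|_{H^\sigma}\les\|v\|_{L^\infty}^{p-1}\|v\|_{H^\sigma}.$$
\end{lem}

\begin{proof}
Using cutoffs, it suffices to treat the line. Fix an integer $N>p+1/2$. Let $o(v,I)$ be the distance in $L^\infty(3I)$ from $v$ to the polynomials of degree less than $N$. Then
\begin{equation}\label{osc}
\|v\|_{H^\sigma}^2\approx\|v\|_{L^2}^2+\sum_I|I|^{1-2\sigma}o(v,I)^2,
\end{equation}
where $I$ runs over the dyadic intervals of length at most $1$; see \cite[\S3.5.1]{Tr}. For a polynomial $P$ of degree less than $N$, put $M=M(P,I)=\|P\|_{L^\infty(3I)}$ and
$$E(P,I)=M^p\sum_{j=1}^{N-1}\Big(\frac{|I|^j\|P^{(j)}\|_{L^\infty(3I)}}M\Big)^{N/j},\qquad E(0,I)=0 .$$
Markov's inequality gives $E\les M^p$. We claim that
\begin{gather}
o(P_+^p,I)\les E(P,I),\label{Ea}\\
E(P+Q,I)\les E(P,I)+\big(M(P,I)+M(Q,I)\big)^{p-1}M(Q,I),\label{Eb}\\
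\sum_{I\subset J,\ |I|=2^{-k}|J|}E(P,I)^2\les2^{-2pk}E(P,J)^2,\label{Ec}
\end{gather}
with constants independent of $k$.

If $E\ll M^p$, then $|P|\ge M/2$ on $3I$, and the chain rule gives $|I|^N|(P_+^p)^{(N)}|\les E$. Otherwise $o(P_+^p,I)\le M^p\les E$. This proves \eqref{Ea}. If $M(Q,I)\ge M(P,I)/2$, then \eqref{Eb} follows from $E\les M^p$. Otherwise $M(P+Q,I)\approx M(P,I)$, and \eqref{Eb} follows from Markov's inequality for $Q$, since $N/j\ge1$.

For \eqref{Ec}, normalize $|J|=M(P,J)=1$. If $E(P,J)\ll1$, then $|P|\approx1$ on $3J$ and $E(P,I)\les2^{-kN}E(P,J)$. This suffices because $2N-1>2p$. If $E(P,J)\approx1$, let $d_I$ be the minimum of $1$ and $|I|+\operatorname{dist}(I,\{z\in\mathbb C:P(z)=0\})$. Then $M(P,I)\les d_I$, and factoring $P$ gives $E(P,I)\les M(P,I)^p(|I|/d_I)^N$. The sum in \eqref{Ec} is therefore bounded by a multiple of
$$|I|^{2p}\sum_{l\ge1}l^{2p-2N}+2^k|I|^{2N}\les2^{-2pk}.$$

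Now let $P_I$ be a best approximation to $v$ on $3I$, and put $E_I=E(P_I,I)$ and $A=\|v\|_{L^\infty}^{p-1}$. By \eqref{Ea}, $o(v_+^p,I)\les A\,o(v,I)+E_I$. For $I\subset J$ we have $M(P_I-P_J,I)\le2o(v,J)$. Hence \eqref{Eb} and \eqref{Ec} give
$$\sum_{I\subset J,\ |I|=2^{-k}|J|}|I|^{1-2\sigma}E_I^2\le|J|^{1-2\sigma}\Big(C2^{-k(2p+1-2\sigma)}E_J^2+C_kA^2o(v,J)^2\Big).$$
Fix $k$ so that the coefficient of $E_J^2$ is at most $1/2$. In the first $k$ generations we use $E_I\les A\|v\|_{L^\infty(3I)}$ and Sobolev embedding. Summing over the generations gives $\sum_I|I|^{1-2\sigma}E_I^2\les A^2\|v\|_{H^\sigma}^2$, and \eqref{osc} completes the proof.
\end{proof}

\begin{lem}\label{L-NL}
Let $F\in\mathcal F_p$, $1\le\sigma<p+1/2$, $a,\gamma\in\R$ and $\gamma'=\gamma-a(p-1)$. Then
\begin{equation}\label{NL1}
\|\jr^\gamma F(v)\|_\sigma\les\|\jr^av\|_{L^\infty}^{p-1}\|\jr^{\gamma'}v\|_\sigma .
\end{equation}
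If $b$ is smooth and $\|u\|_{L^\infty}+\|\jr v\|_{L^\infty}\le1$, then
\begin{equation}\label{NL2}
\|\jr^\gamma b(u)F(v)\|_\sigma\les\|\jr^av\|_{L^\infty}^{p-1}\big(\|\jr^{\gamma'}v\|_\sigma+\|\jr^{\gamma'-1}u\|_\sigma\big).
\end{equation}
\end{lem}

\begin{proof}
The orbits of each $X\in Y$ are lines or circles. On each orbit, apply Lemma \ref{L-comp} to $\omega\cdot v$, together with the standard Moser estimate $\|b(u)h\|_{H^\sigma}\les\|h\|_{H^\sigma}+\|h\|_{L^\infty}\|u\|_{H^\sigma}$. By \eqref{fub},
$$\|b(u)F(v)\|_\sigma\les\|v\|_{L^\infty}^{p-1}\big(\|v\|_\sigma+\|v\|_{L^\infty}\|u\|_\sigma\big),$$
and the last term is absent when $b=1$. Apply this to $\tilde\chi_ju$ and $\tilde\chi_jv$, where $\tilde\chi_j$ is a dyadic cutoff equal to $1$ on the support of $\chi_j$. Then sum using \eqref{loc}.
\end{proof}

\section{Local energy and Strichartz estimates}\label{S3}

\subsection{Local energy estimates}
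Time norms are taken over $[0,\infty)$. For a fixed $\gamma>1/2$, put
$$\nn u_\sigma=\|\pa u\|_{L^\infty H^\sigma_Y}+\|\jr^{-\gamma}\pa u\|_{L^2H^\sigma_Y}+\|\jr^{-\gamma-1}u\|_{L^2H^\sigma_Y}.$$

\begin{lem}\label{L-LE}
Let $n\ge3$ and $\sigma\ge0$, and assume {\rm(H1)} or {\rm(H2)}. The solution of $\Box_\gm u=G$ with data $(f,g)$ satisfies
$$\nn u_\sigma\les\|(\nabla f,g)\|_\sigma+\|\jr^\gamma G\|_{L^2H^\sigma_Y},$$
and $\pa u$ is continuous in time with values in $H^\sigma_Y$.
\end{lem}

\begin{proof}
For integer $\sigma$, this estimate is \cite[Lemmas 3.4 and 3.5]{Wa}. Regard $u$ as a linear function of $(|D|f,g,\jr^\gamma G)$ and interpolate. Continuity follows by density.
\end{proof}

\subsection{Weighted Strichartz estimates}
In the rest of this section the metric is flat and $n\ge4$.

\begin{lem}\label{L-Str}
If $\sigma>m$ and $0\le a<\min(\sigma-1,m-1/2)$, then
\begin{equation}\label{Str1}
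\|\jr^ae^{it|D|}f\|_{L^2L^\infty}\les\|f\|_\sigma .
\end{equation}
If $2\le q<\infty$ and $\sigma>n/2-1/q$, then
\begin{equation}\label{Str2}
\|e^{it|D|}f\|_{L^qL^\infty}\les\|f\|_\sigma .
\end{equation}
\end{lem}

\begin{proof}
We start from the sector estimate of Klainerman and Tataru \cite{KT}, allowing the sector to depend on $x$. Let $\lambda>0$ and $d\les1$. Suppose that $b(x,\xi)$ is supported where $|\xi|\approx\lambda$ and $|\xi_\perp|\les\lambda d$, and that $|\pa_\parallel^j\pa_\perp^\alpha b|\les\lambda^{-j}(\lambda d)^{-|\alpha|}$. Here $\parallel$ and $\perp$ denote the components of $\xi$ relative to $x$. Set
$$T_bf=\int e^{i(x\cdot\xi+t|\xi|)}b(x,\xi)\hat f(\xi)\,d\xi .$$
The product $b(x,\cdot)\bar b(x',\cdot)$ obeys the same bounds as $b(x,\cdot)$. By stationary phase, the kernel of $T_bT_b^*$ is $O(\lambda^nd^{n-1}(1+\lambda d^2|t-t'|)^{-m})$, uniformly in $x,x'$. Since $m>1$,
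\begin{equation}\label{sector}
\|T_bf\|_{L^2L^\infty}\les\lambda^md^{m-1}\|f\|_{L^2}.
\end{equation}
With $d=1$, the same kernel bound gives the factor $\lambda^{n/2-1/q}$ in $L^qL^\infty$. Summing over $\lambda$ gives the classical estimate \eqref{Str2}.

For \eqref{Str1} we may assume $\sigma\le n/2$. Let $f_\mu$ be the spectral piece of $f$ on which $\Lambda\approx\mu$, with $\mu\ge1$ dyadic. Let $N(\mu,R)$ be the norm of $e^{it|D|}f_\mu$ in $L^2L^\infty(\jr\approx R)$. By \eqref{sob} and Lemma \ref{L-LE}, for every $\epsilon>0$,
\begin{equation}\label{low}
N(\mu,R)\les R^{1/2-m+\epsilon}\mu^{n/2+\epsilon}\|f_\mu\|_{L^2}.
\end{equation}
We claim that
\begin{equation}\label{high}
N(\mu,R)\les R^{1-m}\mu^m\|f_\mu\|_{L^2}\qquad(\mu\ge R).
\end{equation}
Summing \eqref{low} over $\mu<R$ and \eqref{high} over $\mu\ge R$ gives $R^{1-\sigma+2\epsilon}\|f\|_\sigma$, which proves \eqref{Str1}.

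For $R\les1$, \eqref{high} follows from \eqref{sector} with $d=1$. Let $R\gg1$, and consider the piece of $f_\mu$ with $|\xi|\approx\lambda\les\mu$. Put $\theta=\min(1,\mu/(\lambda R))$, so that $\theta\gtrsim1/\mu$. Split the Fourier integral smoothly into the region $|\xi_\perp|\les\lambda\theta$ and the regions $|\xi_\perp|\approx\lambda d$, where $d=2^j\theta$ and $\theta<d\les1$. The first region is estimated by \eqref{sector}. In the others, integrate by parts $n$ times using
$$\frac1{i|x\wedge\xi|^2}\sum_{j<k}(\xi_jx_k-\xi_kx_j)(\xi_j\pa_{\xi_k}-\xi_k\pa_{\xi_j}),$$
which reproduces $e^{i(x\cdot\xi+t|\xi|)}$. Its coefficients have size $(R\lambda d)^{-1}$. A rotation costs $1/d\les\mu$ when it falls on a symbol, and it costs $\mu$ in $L^2$ when it falls on $\hat f_\mu$. So each step gains $\mu/(R\lambda d)=\theta/d$. By \eqref{sector}, all the regions together contribute at most a multiple of
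$$\lambda^m\theta^{m-1}\|f_\mu\|_{L^2}\le\lambda(\mu/R)^{m-1}\|f_\mu\|_{L^2}.$$
Summing over dyadic $\lambda\les\mu$ proves \eqref{high}.
\end{proof}

\begin{lem}\label{L-inh}
Let $\sigma,a$ be as in \eqref{Str1}, let $2<q<\infty$, and let $\gamma>1/q$. If $\Box u=G$, then
\begin{multline*}
\|\pa u\|_{L^\infty H^\sigma_Y}+\|\jr^{-\gamma}\pa u\|_{L^qH^\sigma_Y}+\|\jr^a\pa u\|_{L^2L^\infty}\\
\les\|(\nabla f,g)\|_\sigma+\|\jr^\gamma G\|_{L^{q'}H^\sigma_Y}.
\end{multline*}
The bound on the first two terms holds for all $\sigma\ge0$.
\end{lem}

\begin{proof}
Lemma \ref{L-LE} and H\"older's inequality give $\|\jr^{-\gamma}e^{it|D|}f\|_{L^qL^2}\les\|f\|_{L^2}$. By commuting with $Y$ and interpolating, this estimate and its dual extend to $H^\sigma_Y$. Compose the dual estimate with the three homogeneous estimates. Since $q'<2$, the Christ--Kiselev lemma \cite{CK} gives the retarded bounds.
\end{proof}

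\section{Glassey conjecture with dimension $4$}\label{S4}

We prove Theorem \ref{T1}; the argument is the same for all $n\ge3$. Take $\gamma=m(p-1)/2$, which exceeds $1/2$ because $p>p_c$. Write $N(u)=\sum b_l(u)F_l(\pa u)$. By \eqref{sob} and Sobolev embedding,
$$\|u\|_{L^\infty}+\|\jr^m\pa u\|_{L^\infty}\les\nn u_\sigma .$$
Suppose that $\nn u_\sigma$ and $\nn{\tilde u}_\sigma$ are small. Then \eqref{NL2}, with $a=m$ and $\gamma'=-\gamma$, gives
\begin{equation}\label{it1}
\|\jr^\gamma N(u)\|_{L^2H^\sigma_Y}\les\nn u_\sigma^p .
\end{equation}
We also have the pointwise bound
$$|N(u)-N(\tilde u)|\les(|\pa u|+|\pa\tilde u|)^{p-1}\big(|\pa(u-\tilde u)|+\jr^{-1}|u-\tilde u|\big),$$
and therefore
\begin{equation}\label{it2}
\|\jr^\gamma(N(u)-N(\tilde u))\|_{L^2L^2}\les(\nn u_\sigma+\nn{\tilde u}_\sigma)^{p-1}\nn{u-\tilde u}_0 .
\end{equation}

Let $u_0=0$, and let $u_{k+1}$ solve $\Box_\gm u_{k+1}=N(u_k)$ with data $(f,g)$. For small $\ep$, Lemma \ref{L-LE} and \eqref{it1} give $\nn{u_k}_\sigma\le C\ep$ for all $k$. By \eqref{it2}, the sequence is Cauchy for $\nn\cdot_0$. Its limit solves the equation, and $\nn u_\sigma\le C\ep$ by weak compactness. Continuity in time follows from \eqref{it1} and Lemma \ref{L-LE}. Uniqueness follows from the energy inequality, because $u$ and $\pa u$ are bounded on finite time intervals.\qed

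\section{High dimensional wave equations}\label{S5}

We prove Theorem \ref{T2}. It suffices to find analogues of \eqref{it1} and \eqref{it2}, since the iteration is the same.

Suppose first that $p<3$. Then $p>p_*(n)$ implies
$$p>p_c,\qquad p(p-1)>1,\qquad p>m-\tfrac12 .$$
So we can choose $\sigma$ and $a$ with
$$m<\sigma<p+\frac12,\qquad\frac1{p-1}-\frac12<a<\min\Big(\sigma-1,m-\frac12\Big).$$
Put $1/q=(3-p)/4$ and $\gamma=a(p-1)/2$. Then $2<q<\infty$, $\gamma>1/q$ and $1/q'=1/q+(p-1)/2$. By \eqref{NL1} and H\"older's inequality in time,
$$\|\jr^\gamma F(\pa u)\|_{L^{q'}H^\sigma_Y}\les\|\jr^a\pa u\|_{L^2L^\infty}^{p-1}\|\jr^{-\gamma}\pa u\|_{L^qH^\sigma_Y}.$$
The corresponding bound for differences holds with $\sigma=0$. Thus the iteration closes by Lemma \ref{L-inh}. The solution is strong, since $p-1<2$.

If $p\ge3$, then $p>p_*(n)$ implies $(p-1)(m-p)<1$. So we can choose $\sigma$ with $n/2-1/(p-1)<\sigma<p+1/2$. By \eqref{Str2} with $q=p-1$ and \eqref{NL1},
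\begin{gather*}
\|\pa u\|_{L^\infty H^\sigma_Y\cap L^{p-1}L^\infty}\les\|(\nabla f,g)\|_\sigma+\|\Box u\|_{L^1H^\sigma_Y},\\
\|F(\pa u)\|_{L^1H^\sigma_Y}\les\|\pa u\|_{L^{p-1}L^\infty}^{p-1}\|\pa u\|_{L^\infty H^\sigma_Y}.
\end{gather*}
Differences are estimated in the energy norm.\qed

\section{Breakdown by focusing}\label{S6}

In this section and the next we use the coordinates
$$s=t+r-1,\qquad\eta=t-r+1,\qquad\tau=2-\eta,$$
so that $2r=\tau+s$ and $2(1-t)=\tau-s$. Let $K=\{t\ge0,\ s\le0\}$ be the backward cone with tip $(1,0)$. For radial $u$, put
$$v=u_t,\qquad Z=r^m(u_t+u_r),\qquad W=r^m(u_t-u_r),\qquad U=r^mv=\tfrac12(Z+W).$$
For $r>0$, the equation $\Box u=G$ is equivalent to
\begin{equation}\label{sys}
2\pa_\eta Z=r^mG-\frac mrW,\qquad2\pa_sW=r^mG+\frac mrZ .
\end{equation}

We will solve the following Goursat problem on a rectangle contained in $\{|s|,|\eta|\le a\}$. Let $G$ be $0$, $|v|^p$, or $-v^p$ with $p$ an integer. Prescribe
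$$Z=\zeta(s)\ \text{ on }\eta=\eta_0,\qquad v=h(\eta)\ \text{ on }s=0,\qquad\|\zeta\|_{C^1}+\|h\|_{C^0}\les\ep .$$
For small $a$ and $\ep$, the integrated form of \eqref{sys} is a contraction in $C^0$. It has a unique solution of size $O(\ep)$, with a constant independent of $a$. Differentiating the first equation in $s$ gives $\pa_sZ=\zeta'+O(a\ep)$. The second equation then gives
\begin{equation}\label{Us}
\pa_sU=\tfrac12\zeta'(s)+\tfrac m4\zeta(s)+O(a\ep+\ep^p).
\end{equation}

In the rest of this section $F=|u_t|^p$ and $p$ is not an integer. The next two lemmas hold for every $n\ge2$.

\subsection{The data}

\begin{lem}\label{L-data}
There are $a,c>0$ and small smooth radial data, with $g_\ep\le-c\ep$ for $r\le1+c$, such that any strong or Lipschitz solution in $K$ has the following properties for $-a/4\le s\le0$:
\begin{enumerate}
\item[(a)] $Z$ is a smooth function of $s$ on $\eta=a/4$;
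\item[(b)] $v=0$ at $s=0$, and $v\le-c\ep|s|$, when $a/2\le\eta\le a$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi(\eta)=\exp(2/a-1/(a/2-\eta))$ for $\eta<a/2$, and $\phi=0$ otherwise. Then $|\phi^{(j)}|\les_{j,\theta}\phi^\theta$ for every $\theta<1$. Solve the Goursat problem on $\{-a\le s\le0\le\eta\le a\}$ with $\eta_0=0$, $\zeta=2\ep s$ and $h=-\ep(\phi+\nu)$, where $0<\nu<1$. Fix $a$ small. By \eqref{Us},
\begin{equation}\label{neg}
-U\gtrsim\ep(\phi+\nu+|s|).
\end{equation}
In particular $U\ne0$, so the solution is smooth.

We claim that $\pa_\eta^k(Z,W)$ and $\pa_s\pa_\eta^k(Z,W)$ are $O_k(\ep)$, uniformly in $\nu$. This holds for $k=0$. Assume it for all $j<k$. Integrating from $s=0$ and using \eqref{neg}, we get
$$|\pa_\eta^jU|\les\ep(|U|/\ep)^\theta\qquad(j<k).$$
Take $\theta$ so close to $1$ that $k(1-\theta)<p-1$. The chain rule then shows that $\pa_\eta^j|U|^p$ and $\pa_s\pa_\eta^j|U|^p$ are $O(\ep^p)$ for $j<k$, and that
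$$|\pa_\eta^k|U|^p|\les\ep^p+\ep^{p-1}|\pa_\eta^kU|.$$
The first equation in \eqref{sys} now bounds $\pa_\eta^kZ$ and $\pa_s\pa_\eta^kZ$. The second, with Gronwall's inequality in $s$, bounds $\pa_\eta^kW$ and $\pa_s\pa_\eta^kW$. This proves the claim.

On the set $\{\eta\le\max(|s|,a/4)\}$ we have $|U|\gtrsim\ep$. There we differentiate \eqref{sys} repeatedly in $s$, integrating the first equation from $\eta=0$, and find that all derivatives of $(Z,W)$ are $O(\ep)$. Now let $\nu\to0$. The segment $\eta=-s$ lies in this set, so we obtain smooth values of $(u_t,u_r)$ at $t=0$ for $1-a\le r\le1$, with $u_t\le-c\ep$. Extend them to small smooth radial data, keeping $u_t\le-c\ep$ for $r\le1+c$ after decreasing $c$. By uniqueness, any solution as in the lemma agrees with the Goursat solution on $K\cap\{\eta\le a\}$. This gives (a) and (b).
\end{proof}

\subsection{Expansion from the tip}

\begin{lem}\label{L-tip}
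Let $u$ be a solution in $K$ with the data of Lemma \ref{L-data}. If $u$ is Lipschitz, then $p\ge m$. If $u$ is strong on $[0,1]$, then $p\ge m-1/(p-1)$.
\end{lem}

\begin{proof}
Put $q=m$ in the first case and $q=m-1/(p-1)$ in the second, and suppose that $q>p$. By uniqueness $u$ is radial. The energy inequality for difference quotients bounds $\nabla\pa u$ in $L^2$ on the slices of $K$, so $Z$ and $W$ are continuous for $r>0$. We work in
$$\Gamma=\{0<\tau\le\tau_1,\ -\tfrac14\min(\tau,a)\le s\le0\},\qquad\tau_1=2-a/4,$$
where $r\approx\tau\approx1-t$. Constants may depend on $u$.

\emph{Step 1.} In $\Gamma$ we have
\begin{equation}\label{size}
|Z|+|W|\les\tau^q .
\end{equation}
This is clear in the Lipschitz case. In the other case, put $\ell=1-t$. Choose $t'\in[t-\ell/4,t]$ with $\|\pa u(t')\|_{L^\infty}^{p-1}\les1/\ell$, taking $t'=0$ if $t<\ell/4$. The characteristic triangle from $(t,r)$ back to time $t'$ stays in $r\approx\ell$. Gronwall's inequality for \eqref{sys}, with coefficient $C(\|v\|_{L^\infty}^{p-1}+1/\ell)$, gives \eqref{size}.

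\emph{Step 2.} Let $k=\lfloor p\rfloor$. We construct
$$Z^\sharp=\sum_{j\le k}Z_j(\tau)s^j,\qquad W^\sharp=\sum_{j\le k+1}W_j(\tau)s^j,\qquad v^\sharp=\frac{Z^\sharp+W^\sharp}{2r^m},$$
solving \eqref{sys} through order $s^k$. Let $Z_0,W_0$ be the traces on $s=0$. For $j\ge1$, the coefficient of $s^{j-1}$ in the second equation determines $W_j$. The coefficient of $s^j$ in the first equation has the form
$$-2Z_j'=\tfrac p2\big(|v|^{p-2}v\big)\big|_{s=0}Z_j+g_j,$$
where $g_j$ depends only on coefficients already found. The coefficient of $Z_j$ is integrable in $\tau$, and we take the solution with $Z_j(0+)=0$.

Note that $\tau^{m+(q-m)p}\les\tau^{q-1}$ and $k<q$. Induction, with $s/\tau$ as the variable, therefore gives $|g_j|\les\tau^{q-j-1}$ and $|Z_j|+|W_j|\les\tau^{q-j}$. Let $e_1,e_2$ be the Taylor remainders, after order $s^k$, of the right sides of \eqref{sys} evaluated at $(Z^\sharp,W^\sharp)$. Since $|v|^p$ is locally $C^{k,p-k}$,
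$$|e_1|+|e_2|\les\tau^{q-1}(|s|/\tau)^p .$$

\emph{Step 3.} The differences $R=Z-Z^\sharp$ and $S=W-W^\sharp$ satisfy $S(\tau,0)=0$ and
\begin{equation}\label{RS}
-2\pa_\tau R=B(R+S)-\frac mrS+e_1,\qquad2\pa_sS=B(R+S)+\frac mrR+e_2,
\end{equation}
where
$$|B|\les|v(\tau,s)|^{p-1}+|v(\tau,0)|^{p-1}+\tau^{-1}(|s|/\tau)^{p-1}.$$
Thus $|B|\les1/\tau$, and $\int_{4|s|}^{\tau_1}|B|\,d\tau\les1$ uniformly in $s$.

Suppose that $|R|\les\tau^q(|s|/\tau)^\beta$ for some $0\le\beta\le p$. This holds for $\beta=0$. The second equation in \eqref{RS} gives $|S|\les\tau^q(|s|/\tau)^{\beta+1}$. Put $\beta'=\min(\beta+1,p)$, which is less than $q$. Integrating the first equation from $\tau=4|s|$ gives
$$|R|\les|s|^q+\int_{4|s|}^\tau\rho^{q-1}(|s|/\rho)^{\beta'}d\rho\les\tau^q(|s|/\tau)^{\beta'}.$$
After finitely many steps we obtain
\begin{equation}\label{Rbd}
|R|\les\tau^{q-p}|s|^p,\qquad|S|\les\tau^{q-p-1}|s|^{p+1}.
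\end{equation}

\emph{Step 4.} Fix a small $\tau_0>0$ and let $s\to0^-$. By Lemma \ref{L-data}(a), $R(\tau_1,\cdot)$ is smooth. It is $O(|s|^p)$ and $p\notin\mathbb N$, so it is $o(|s|^p)$. On $[\tau_0,\tau_1]$, the quotient $e_1/|s|^p$ is bounded. It tends to $0$ where $v(\tau,0)\ne0$, and to $r^m|\pa_sv^\sharp(\tau,0)|^p$ where $v(\tau,0)=0$. By Lemma \ref{L-data}(b) and \eqref{Rbd}, this limit is bounded below by a positive constant for $a/2\le\eta\le a$.

Integrate the first equation in \eqref{RS} from $\tau_1$ down to $\tau_0$. The terms containing $S$ are $o(|s|^p)$. The integrating factor is bounded above and below, independently of $s$ and $\tau_0$. Hence
$$\liminf_{s\to0^-}\frac{R(\tau_0,s)}{|s|^p}\ge c>0,$$
with $c$ independent of $\tau_0$. For small $\tau_0$ this contradicts \eqref{Rbd}.
\end{proof}

For $p\notin\mathbb N$, this proves Theorem \ref{T3}(i), and it proves (ii) when $(p-1)(m-p)>1$. The remaining exponents in (ii) satisfy $p<(n-2)/2$, and we treat them next.

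\subsection{Focusing along a spacelike line}
Let $p<(n-2)/2$ and write $x=(x_1,y)$. Take the data of Lemma \ref{L-data} in dimension $n-1$. Since $g_\ep\le-c\ep$ for $|y|\le1+c$, the nonlinearity is smooth there. So for some small $t_1>0$, independent of $\ep$, there is a smooth solution $\mathcal U(t',y)$ on $\{|t'|\le t_1,\ |y|\le1+t_1\}$ which is $O(\ep)$ in every $C^k$.

Choose $\beta>0$ with $5\gamma\beta\le t_1$, where $\gamma=(1-\beta^2)^{-1/2}$. Put $t'=\gamma(t-\beta x_1)$ and $\kappa=\gamma^{-p/(p-1)}$. Then $\kappa\,\mathcal U(t',y)$ solves $\Box u=|u_t|^p$ in dimension $n$. Take small smooth data which agree with its data for $|x_1|\le4$, $|y|\le1+t_1$.

Suppose that $u$ is a strong solution on $[0,2]$, and let
$$D=\{t\ge0,\ |x_1|+t<4,\ |y|+t<1+t_1\}.$$
By uniqueness, $u=\kappa\,\mathcal U$ on $D\cap\{t\le\beta\}$. Thus, for small $h>0$, the solutions $u$ and $u(t+\beta h,x_1+h,y)$ have the same data on the base of the intersection of their domains. By uniqueness again, $(\beta\pa_t+\pa_1)u=0$ in $D$. Therefore $u=\kappa\,\mathcal U(t',y)$ in $D$, where $\mathcal U$ now denotes an extension of the $(n-1)$-dimensional solution.

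The set $D$ contains all points with $t\ge0$, $|x_1|<1$ and $(t',y)\in K$. For almost every $t$, $\pa u(t)$ is bounded. For each such $t$, $\pa\,\mathcal U$ is bounded on $K\cap\{|t'-\gamma t|<\gamma\beta\}$. Finitely many of these sets cover $K$, so $\mathcal U$ is Lipschitz in $K$. Lemma \ref{L-tip}, in dimension $n-1$, gives $p\ge(n-2)/2$, a contradiction. This completes the proof of Theorem \ref{T3} for $p\notin\mathbb N$.

\section{Blow up for radial data}\label{S7}

\subsection{Comparison with a subsolution}

\begin{lem}\label{L-sub}
Let $F(v)$ be $|v|^p$ or $v_+^p$. Let $u_0$ be radial and Lipschitz on $\{0\le t\le1,\ s\le a\}$, with
$$\Box u_0=F(\pa_tu_0)-E,\qquad E\ge0,\qquad E=0\text{ in }K .$$
Suppose that, for all small $\delta>0$,
\begin{equation}\label{Elow}
\iint_{t\ge0,\ 0\le s\le\delta,\ \eta\le1}E\,ds\,d\eta\ge c\,\delta^{\kappa+1}.
\end{equation}
Let $u$ be a causal weak solution of $\Box u=F(u_t)$ on $[0,2]$ with the same data as $u_0$ for $r\le1+a$. Then $\kappa\ge m-1/(p-1)$. If $u$ is locally Lipschitz, then $\kappa\ge m$.
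\end{lem}

\begin{proof}
Let $w$ be the spherical mean of $u-u_0$, extended by zero to $t<0$. By causality, $w=0$ for $s\le0$. Put $V=F'(\pa_tu_0)$, which is bounded. By Jensen's inequality and convexity, for $t>0$,
$$\Box w=Vw_t+N,\qquad N\ge E,\qquad N\ge c(w_t)_+^p-C .$$
Here $N$ is locally integrable, and we set $N=V=0$ for $t<0$.

Define $Z,W$ from $w$. We work in $0\le s\le\delta$, $\tau\ge L\delta$, where $L$ is a large constant and $r\approx\tau$. Put
$$\mathcal N(\eta)=\int_{-\delta}^\eta\!\int_0^\delta r^mN\,ds\,d\eta',\qquad\mathcal Z(\eta)=\sup_{\eta'\le\eta}\int_0^\delta|Z(s,\eta')|\,ds .$$
The system \eqref{sys} reads
$$2\pa_\eta Z=r^mN+\tfrac12VZ+O(\tau^{-1})W,\qquad2\pa_sW=r^mN+\tfrac12VW+O(\tau^{-1})Z .$$
The terms containing $V$ produce integrating factors that are bounded above and below. Integrating the second equation from $s=0$, we get
$$W\ge-C\mathcal Z/\tau,\qquad|W|\le C(\mathcal N'+\mathcal Z/\tau).$$
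Integrate the first equation in $\eta$ and then in $s$. The contribution of $W$ is at most $C(\delta/\tau)(\mathcal N+\mathcal Z)$, so
$$\mathcal Z\le C\mathcal N+\frac CL(\mathcal N+\mathcal Z),\qquad\int_0^\delta Z\,ds\ge c\mathcal N-\frac CL(\mathcal N+\mathcal Z).$$
For large $L$, it follows that $\mathcal Z\les\mathcal N$ and $\int_0^\delta(Z+W)\,ds\gtrsim\mathcal N$. With $\mathcal Y=\mathcal N/\delta$, this gives
\begin{equation}\label{avg}
\frac1\delta\int_0^\delta(w_t)_+\,ds\gtrsim\tau^{-m}\mathcal Y .
\end{equation}

By \eqref{Elow}, $\mathcal Y\gtrsim\delta^\kappa$ for $\eta\ge1$. Suppose that $\kappa<m$ and restrict to $L\delta\le\tau\le2L\delta$. Then the right side of \eqref{avg} tends to infinity as $\delta\to0$, so $u$ is not locally Lipschitz. Moreover, Jensen's inequality and the last lower bound for $N$ give
$$\mathcal Y'\gtrsim\delta^{-m(p-1)}\mathcal Y^p$$
for small $\delta$. Since $\mathcal Y$ stays finite on an interval of length $L\delta$, its value at $\tau=2L\delta$ is $O(\delta^{m-1/(p-1)})$. Letting $\delta\to0$ gives $\kappa\ge m-1/(p-1)$.
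\end{proof}

\subsection{Subsolutions with $\kappa=p$}
Let $F=v_+^p$, or let $F=|v|^p$ with $p$ odd. Then $F=F_0+c_0v_+^p$, where $c_0>0$ and $F_0$ is the polynomial $0$ or $-v^p$. Let $t_0=1/(2m)$, and solve
$$\dot v^b=\ep+F(v^b),\qquad v^b(t_0)=0 .$$
Then $u^b=\int_0^tv^b\,dt'+\ep r^2/(2n)$ solves $\Box u^b=F(u^b_t)$ for $|t|\le1$. For $t<t_0$ we have $v^b<0$, so $u^b$ is smooth there and solves the equation with $F_0$. Near $(t,r)=(0,1)$,
$$\pa_sU^b=\tfrac12r^m(\dot v^b+mv^b/r)=\ep/4+O(a\ep+\ep^p).$$

Solve the Goursat problem on $\{|s|,|\eta|\le a\}$ with $G=F_0(v)$, $\eta_0=a$ and $\zeta=Z^b(\cdot,a)$. On $s=0$, prescribe $v=\chi(\eta)v^b$, where $0\le\chi\le1$ is smooth, $\chi=0$ for $\eta\le a/2$, and $\chi=1$ near $a$. The solution is smooth and is $O(\ep)$ in every $C^k$. By uniqueness it agrees with that of $u^b$ near $\eta=a$. Gluing it to $u^b$ on $\eta\ge a$ gives a radial function $u_0$ on $\{0\le t\le1,\ s\le a\}$. Here $E=c_0(\pa_tu_0)_+^p$ in the rectangle, and $E=0$ elsewhere.

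By \eqref{Us}, applied to both solutions, $\pa_sU\ge\ep/8$ in the rectangle. Since $U\le0$ on $s=0$, we get $E=0$ in $K$. Since $U=0$ on $\{s=0,\ \eta\le a/2\}$, we get $E\gtrsim\ep^ps^p$ for $s\ge0$ and $0\le\eta\le a/2$. So \eqref{Elow} holds with $\kappa=p$.

Cutting off the data of $u_0$ outside $r\le1+a/2$ gives small smooth data. For odd $p$, the condition $p<p_*(n)$ implies $(p-1)(m-p)>1$. Lemma \ref{L-sub}, with $a/2$ in place of $a$, therefore proves Theorem \ref{T3}(i)--(iii) for odd $p$. When $F=v_+^p$, the construction is linear for $t<t_0$, so the data are $\ep$ times a fixed pair. This proves Theorem \ref{T4} when $(p-1)(m-p)>1$.

\subsection{A fixed profile for odd $p$}
Choose radial $f,g\in C_0^\infty$ with
$$f=\frac{2n+1}{2n}r^2,\qquad g=1-r^2\qquad(r\le3).$$
For small $\ep$, let $u_0$ be the smooth solution of $\Box u_0=(\pa_tu_0)^p$ on $[0,1]$ with data $\ep(f,g)$. For $r\le2$,
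$$\pa_t^2u_0=\ep(2n+1-2nt)+O(\ep^p)>0 .$$
Hence $\pa_tu_0\ge0$ in $K$. On the other hand, $\pa_tu_0\le\ep(1-r^2+Ct)\le-c\ep s$ for $0\le t\le cs$ and small $s>0$. Thus $E=2(-\pa_tu_0)_+^p$ satisfies \eqref{Elow} with $\kappa=p+1$. Lemma \ref{L-sub} gives the last assertion of Theorem \ref{T3}.\qed

\section{Blow up along a plane front}\label{S8}

It remains to prove Theorem \ref{T4} when $p(p-1)<1$. In this case $p<2\le m$. We now write
$$x=(x_1,y),\qquad s=t-x_1,\qquad\eta=t+x_1,\qquad\Box=4\pa_s\pa_\eta-\Delta_y .$$
By a free wave we mean a solution of $\Box u=0$ with data in $C_0^\infty$. All its derivatives are $O((1+t)^{-m})$.

\subsection{The data}

\begin{lem}\label{L-plane}
There are $s_0>0$ and a free wave $u_0$ with the following properties:
\begin{enumerate}
\item[(a)] near the origin, $u_0$ is $s^2/2$ plus an affine function of $x$;
\item[(b)] in $\{t\ge0,\ s\le s_0\}$, we have $\pa_tu_0\le0$ outside $\{s>0,\ t\le1,\ |x|\le2\}$.
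\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1.} Let $\phi$ be smooth, with $\phi=0$ on $(-\infty,-4]$ and $\phi'>0$ on $(-4,\infty)$. With $\varrho=|x+2e_1|$, set
$$b_0=-\int_1^\infty\phi(t-\varrho z)(z^2-1)^{m-1}dz .$$
This solves the wave equation for $\varrho>0$, because $\Box$ of the integrand is $\pa_z[(z^2-1)^m\phi'(t-\varrho z)]/\varrho$. Cut off its data within $x_1<-1$. This gives a free wave, still called $b_0$, which is unchanged in $\{t\ge0,\ s\le1\}$. In this region $\pa_tb_0\le0$. Restricting the integral to $1\le z\le1+1/(2\varrho)$, we also find that
\begin{equation}\label{dom}
\pa_tb_0\le-c(1+t)^{-m}\qquad(s\le1,\ |x|\le t+1).
\end{equation}
Normalize $\phi$ so that $\pa_tb_0(0,0)=-1$.

There is an affine function $\ell(x)$ such that the solution $d=-t+s^2/2+\ell-b_0$ vanishes to second order at the origin. Multiply the data of $d$ by a cutoff to $|x|\le\rho$, equal to $1$ near $0$, and let $b_1$ be the resulting free wave. By scaling, $|\pa_tb_1|\les\rho(1+t/\rho)^{-m}$. For small $\rho$, the sum $b=b_0+b_1$ therefore still satisfies \eqref{dom} and $\pa_tb\le0$ in $s\le1$. Near the origin, $b=-t+s^2/2+\ell$.

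\emph{Step 2.} Take $\chi\in C_0^\infty(\R^{n-1})$ with very small support, such that $0\le\chi\le1$, $\chi=1$ near $0$, and $\Delta\chi\le0$ where $\chi\ge1/2$. For small $\kappa>0$, take a smooth $0\le G\le1$ with $G(\eta)=1$ for $\eta\le\kappa/2$ and $G(\eta)=0$ for $\eta\ge\kappa$. On $\{s\le0\le t\}$, define $u_1$ by its Fourier transform in $y$:
$$\hat u_1(s,\eta,k)=-\hat\chi(k)\int_\eta^\infty G(\eta')J_0\Big(|k|\sqrt{s(\eta-\eta')}\Big)d\eta' .$$
The function $J_0(\sqrt z)$ is entire, and all its derivatives are bounded for $z\ge0$. So $u_1$ is smooth, and $\Box u_1=0$ by Bessel's equation. By the Paley--Wiener theorem, its value at $y$ depends only on $\chi$ within distance $\kappa$ of $y$. Thus $u_1$ is supported in a small box where $|s|\le\eta\le\kappa$, and it equals $\eta$ plus a constant near the origin. We may assume that $\pa_tb=-1+s$ in this box.

The formula for $\hat u_1$ gives
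$$\pa_s\pa_tu_1=\pa_s^2u_1+\tfrac14\Delta_yu_1=O(\kappa),\qquad\pa_tu_1|_{s=0}=G\chi+\tfrac14\Delta\chi\int_\eta^\infty(\eta'-\eta)G(\eta')\,d\eta' .$$
The last integral lies in $[0,\kappa^2]$. By the choice of $\chi$, we have $\pa_tu_1|_{s=0}\le1$ for small $\kappa$. So in the box, $\pa_t(b+u_1)$ is increasing in $s$ and nonpositive at $s=0$. It follows that $\pa_t(b+u_1)\le0$ on all of $\{s\le0\le t\}$.

\emph{Step 3.} Extend the data of $u_1$ smoothly to $x_1<0$, with support in $|x|\le1$, so that $u_1$ remains $\eta$ plus a constant near the origin. Put $u_0=b+u_1$. Since $\eta-t=x_1$, (a) holds. For $t\ge1$ we have $\pa_tu_1=0$ on $s=0$, so $|\pa_tu_1|\les|s|(1+t)^{-m}$. Also $u_1$ is supported in $|x|\le t+1$. Now (b) follows from \eqref{dom} when $s_0$ is small.
\end{proof}

\subsection{Proof of blow up}
Let $u$ be a global causal weak solution with the data of $\ep u_0$, and put $w=u-\ep u_0$. Constants may depend on $\ep$. The function $\ep u_0$ solves $\Box u=(u_t)_+^p$ in every backward cone on which $\pa_tu_0\le0$. By causality and Lemma \ref{L-plane}(b), in the region $s<s_0$ both $w$ and $(u_t)_+$ are supported in
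\begin{equation}\label{supp}
\{s\ge0,\ |y|\le2+\sqrt{s(\eta+2)}\}.
\end{equation}
In a small backward cone near the origin, the one-dimensional problem $w_{tt}-w_{x_1x_1}=(\ep s+w_t)_+^p$ with zero data has a Lipschitz solution. It has $w_t\ge0$ by d'Alembert's formula. By Lemma \ref{L-plane}(a) and causality, it equals our $w$ there. Hence $u_t\ge\ep s$ near the origin.

Following Zhou \cite{Zh}, we integrate in $y$. Let
$$\mathcal W=\int w\,dy,\qquad\Phi=\int(u_t)_+^p\,dy,\qquad Z=\pa_s\mathcal W .$$
Then $4\pa_s\pa_\eta\mathcal W=\Phi\ge0$, and $\mathcal W$ has zero data and vanishes for $s<0$. So $\pa_\eta\mathcal W\ge0$, and therefore $\pa_t\mathcal W\ge Z$. For almost every small $s>0$, $Z$ is finite and absolutely continuous in $\eta$, with $4\pa_\eta Z=\Phi$. The lower bound for $u_t$ near the origin gives
$$Z\ge cs^p\qquad(\eta\ge1).$$

For $1/s\le\eta\le2/s$, the set \eqref{supp} lies in $|y|\le4$, and $|\pa_tu_0|\les s^m$. Since $p<m$,
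$$\int_{|y|\le4}u_t\,dy\ge Z-Cs^m\ge Z/2 .$$
H\"older's inequality gives $\pa_\eta Z\ge cZ^p$ on this interval, whose length is $1/s$. As $Z$ stays finite, we must have $Z^{p-1}\les s$ at $\eta=1/s$. Thus $s^{p(p-1)}\les s$ for arbitrarily small $s$, which is impossible when $p(p-1)<1$. This completes the proof of Theorem \ref{T4}.\qed

\end{document}
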